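\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{rema}{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\D}{\mathbf D}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}

\title{Admissible exponents for periodic quotients\\ of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The finite subgroups of a non-elementary hyperbolic group $G$ determine an integer $e$ which divides $n$ whenever they embed in $G/G^n$. We prove that $G/G^n$ is infinite for every large multiple $n$ of $e$ if $e$ is odd, of $2e$ if $4$ divides $e$, and of $4e$ otherwise. The first two conditions are optimal for every value of $e$. The construction extends to acylindrical actions of groups whose finite $2$-subgroups have bounded order.
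\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Historical background}

For a group $G$, let $G^n$ be the subgroup generated by all $n$-th powers. The Burnside problem asks whether $G/G^n$ is finite when $G$ is a non-abelian free group of finite rank. The answer is negative for all large $n$. This is due to Novikov and Adian \cite{NA} for odd exponents, and to Ivanov \cite{Iv} and Lysenok \cite{Ly96} for even ones.

Gromov \cite{Gro} conjectured that every non-elementary hyperbolic group $G$ has an infinite quotient of finite exponent. Ol'shanski\u\i\ \cite{Ol} settled the torsion-free case, and Ivanov and Ol'shanski\u\i\ \cite{IO} the general one: there is an integer $p$, which we call a \emph{modulus} for $G$, such that $G/G^n$ is infinite for all large multiples $n$ of $p$. Building on the work of Delzant and Gromov \cite{DG}, Coulon \cite{Cou} found a geometric proof of this theorem which applies to many other actions on hyperbolic spaces.

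If $G$ has torsion, one cannot always take $p=1$. The known moduli are much larger than the obvious obstructions require. The one in \cite{IO} is a common multiple of the exponents of the holomorphs of the finite subgroups, times a power of $2$ exceeding the orders of these subgroups. The main theorem of \cite{Cou} requires $n$ to be divisible by $2^{\mu+6}\mu$, where $\mu$ is the exponent of a family of groups modelling the torsion of $G$. Odd moduli are given in \cite{Cou16} for groups without involutions, when the relevant holomorphs have odd exponent.

\paragraph{Main results.}
Let $F$ be a finite subgroup of $G$, and $\Aut_G(F)$ the group of automorphisms of $F$ induced by its normalizer. We write $e_G(F)$ for the exponent of $F\rtimes\Aut_G(F)$. The \emph{local exponent} $e(G)$ is the least common multiple of these numbers. If the finite subgroups of $G$ embed in $G/G^n$, then $e(G)$ divides $n$ (Lemma~\ref{local}). One may hope that, for large $n$, this is the only obstruction. We show that it is not, and that a factor of at most $4$ repairs it. Set
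\[
p(e)=\begin{cases}
e & \text{if $e$ is odd},\\
2e & \text{if } e\equiv 0 \pmod 4,\\
4e & \text{if } e\equiv 2 \pmod 4.
\end{cases}
\]

\begin{theo}\label{main}
Let $G$ be a non-elementary hyperbolic group with local exponent $e$, and $S$ a finite subset of $G$. For every sufficiently large multiple $n$ of $p(e)$, the group $G/G^n$ is infinite and the projection $G\to G/G^n$ is injective on $S$.
\end{theo}

\begin{theo}\label{sharp}
Let $e\geq 2$. There is a non-elementary hyperbolic group $G$ with local exponent $e$ such that $G/G^n$ is trivial unless $e$ divides $n$. If $4$ divides $e$, then $G$ can be chosen so that $G/G^n$ is trivial unless $2e$ divides $n$.
\end{theo}

Thus, if $e\not\equiv 2\pmod 4$, an integer is a modulus for all non-elementary hyperbolic groups of local exponent $e$ \emph{if and only if} it is a multiple of $p(e)$. For $e\equiv2\pmod 4$ we determine the best modulus only up to a factor of $4$.

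Theorem~\ref{main} comes from a statement on acylindrical actions. Given a finite group $F$, let $O^2(F)$ be the subgroup generated by its elements of odd order. If $G$ acts on a hyperbolic space $X$, a \emph{germ} is a finite subgroup $F$ such that $O^2(F)$ is normalized by a loxodromic element. This is a variant of the dihedral germs of \cite{Cou}. Let $e(G,X)$ be the least common multiple of the numbers $e_G(F)$, where $F$ runs over the germs. We call $n$ \emph{admissible} if it is an odd multiple of $e(G,X)$, or a common multiple of $8$ and $2e(G,X)$.

\begin{theo}\label{acyl}
Let $G$ be a group with a non-elementary acylindrical action on a hyperbolic length space $X$. Assume that the finite $2$-subgroups of $G$ have bounded order. Then $e(G,X)$ is finite. Given $r>0$, for every sufficiently large admissible $n$ there is a quotient $Q=G/K$ such that
\begin{enumerate}
\item the elliptic subgroups of $G$ embed in $Q$;
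\item an element of $Q$ which is not the image of an elliptic element has order dividing $n$;
\item such elements fall into infinitely many conjugacy classes;
\item $K$ lies in $G^n$ and is not the normal closure of a finite set;
\item for every $x\in X$, the set $\{g\in G : |gx-x|<r\}$ embeds in $Q$.
\end{enumerate}
\end{theo}

Compared with \cite[Theorem~5.9]{Cou}, this weakens both the condition on $n$ and the hypothesis on finite subgroups. It applies for instance to mapping class groups acting on curve graphs.

\subsection*{Strategy of the proof}

As in \cite{DG,Cou}, the group $Q$ is the limit of a sequence $G=G_0\to G_1\to\cdots$ of small cancellation quotients. We take the geometry of a single step from \cite{Cou}. The process can be iterated provided one bounds an integer $m$ with the following property: if $g,hgh^{-1},\dots,h^mgh^{-m}$ generate a suitable finite subgroup of $G_k$, then $h$ normalizes it. This estimate is the source of the large powers of $2$ in the earlier works. For free Burnside groups Lysenok \cite{Ly07} proved it when $16$ divides $n$. Our contribution is a different proof, which rests on three ideas.

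\paragraph{Dates.}
We do not bound $m$ for $G_{k+1}$ in terms of its value for $G_k$. We record the date at which each finite subgroup appears. A long sequence of conjugates produces three elements whose products have prescribed dates. We move them back along the sequence until these dates become contradictory.

\paragraph{A central twist.}
To move back one step, we must replace a reflection of a dihedral group by the perpendicular one. In \cite{Cou} this is done by conjugating with a quarter-turn that centralizes a given subgroup, using a lemma which goes back to Ivanov \cite[Lemma~16.2]{Iv}. We only need to preserve two conjugacy classes. This is achieved by multiplying with a central element, which exists as soon as $8$ divides $n$.

\paragraph{A character.}
The twist relies on identities of dihedral groups, which the finite subgroups of $G$ need not satisfy. We build a class function which restricts to a character of fixed degree on all relevant finite subgroups of all the $G_k$. The identities hold in the kernels of these characters, and passing to the kernels increases $m$ by $O(\log n)$ only.

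\subsection*{Outline of the paper}

Section~\ref{sec:inv} fixes the vocabulary. In Section~\ref{sec:sc} we state the small cancellation results we borrow and study sequences of such quotients. The bound on $m$ is proved in Section~\ref{sec:chains}. Section~\ref{sec:periodic} contains the proofs of the three theorems.

\section{Invariants of a group action}\label{sec:inv}

We write $\Z_n$ for the cyclic group of order $n$ and $\D_n$ for the dihedral group of order $2n$, whose rotation subgroup is $\Z_n$. Our convention for commutators is $[x,y]=x^{-1}y^{-1}xy$.

\subsection{The local exponent}

\begin{lemm}\label{local}
Let $F$ be a finite subgroup of a group $G$. Then $e_G(F)$ divides $n$ if and only if $(tf)^n=t^n$ for all $t\in N_G(F)$ and $f\in F$. This holds in particular if $F$ embeds in $G/G^n$.
\end{lemm}

\begin{proof}
The element $t^{-n}(tf)^n$ lies in $F$. It is given by the same formula in $G$ and in $F\rtimes\Aut_G(F)$. If it is trivial for all $f$, then $t^n$ commutes with $t$ and with every $tf$, so it centralizes $F$. Both assertions follow.
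\end{proof}

\subsection{Geometric invariants}

We follow the conventions of \cite[Sections~2 and~3.1]{Cou}. Let $G$ act by isometries on a $\delta$-hyperbolic length space $X$. The translation length and the stable translation length of $g\in G$ satisfy $\norm g^\infty\leq\norm g\leq\norm g^\infty+8\delta$. A subgroup is \emph{elliptic}, \emph{parabolic} or \emph{loxodromic} if its limit set has zero, one or two points, and \emph{elementary} in these three cases. The elliptic subgroups are those with bounded orbits.

In all the actions below, loxodromic subgroups are virtually cyclic. Such a subgroup $E$ has a maximal finite normal subgroup $C$, and $E/C$ is $\Z$ or $\D_\infty$. Let $E^+$ be the preimage of $\Z$. An element of $E^+$ is \emph{primitive in $E$} if it generates $E^+/C$. We omit $E$ when it is maximal.

Each loxodromic element $g$ has a \emph{cylinder}, which is a thickened quasi-axis. The cylinder depends only on the maximal loxodromic subgroup containing $g$, which is its stabilizer. The element $g$ moves its points by at most $\norm g+65\delta$. If $X$ is a tree, it lies within $27\delta$ of the axis of $g$.

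We use three invariants.
\begin{itemize}
\item $\inj(G,X)$ is the infimum of $\norm g^\infty$ over the loxodromic elements $g$.
\item $A(G,X,\ell)$ is the supremum of $\diam\{x : |sx-x|\leq\ell \text{ for all } s\in S\}$ over the subsets $S$ generating a non-elementary subgroup.
\item $\nu(G,X)$ is the least $m$ such that $\gp{g,h}$ is elementary whenever $h$ is loxodromic and $\gp{g,hgh^{-1},\dots,h^mgh^{-m}}$ is elementary.
\end{itemize}
By \cite[Proposition~3.5]{Cou}, for every $\ell\geq0$,
\begin{equation}\label{margulis}
A(G,X,\ell)\leq(\nu(G,X)+3)\,\ell+A(G,X,420\delta)+24\delta .
\end{equation}

\subsection{Germs}\label{sec:germs}

A finite subgroup normalized by a loxodromic element is centralized by one of its powers. Hence subgroups of germs are germs. A group containing a germ with index two has the same subgroup $O^2$, so it is a germ. In particular every finite subgroup of a loxodromic subgroup is a germ.

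Suppose now that $(G,X)$ is as in Theorem~\ref{acyl}. Then $G$ has no parabolic subgroup and its loxodromic subgroups are virtually cyclic \cite[Theorem~1.1]{Os16}. Moreover $\inj(G,X)>0$ by \cite[Lemma~2.2]{Bow}, while $\nu(G,X)$ and $A(G,X,420\delta)$ are finite by \cite[Lemmas~6.12 and~6.14]{Cou16}. A finite subgroup normalized by a loxodromic element moves the points of a quasi-axis by at most $31\delta$ \cite[Section~2.3]{Cou}, so acylindricity bounds its order. Also $F/O^2(F)$ is a quotient of a Sylow $2$-subgroup of $F$. Consequently there is an integer $M$ such that
\begin{center}
\emph{every germ of $G$ has at most $M$ elements.}
\end{center}
In particular $e(G,X)$ is finite.

\section{Small cancellation theory}\label{sec:sc}

\subsection{A single quotient}

Let $G$ have a non-elementary action on a $\delta$-hyperbolic length space $X$, with virtually cyclic loxodromic subgroups. Let $\mathcal Q$ be a non-empty $G$-invariant family of pairs $(H,Y)$, where $H$ is generated by a loxodromic element with cylinder $Y$ and is normal in $E=\Stab(Y)$. If $C$ is the maximal finite normal subgroup of $E$, then $E/CH$ is $\Z_n$ or $\D_n$ for some $n\geq1$, called the \emph{order} of the pair. We assume that whenever $E/CH$ has even cardinality, $E/H$ contains a \emph{central half-turn}, that is, a central involution mapping to the rotation of order two. Let $\pi\colon G\to\bar G$ be the quotient by the subgroup generated by all the $H$.

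\begin{theo}[Coulon {\cite[Section~4]{Cou}}]\label{sc}
There are universal constants $\delta_0,\delta_1,\Delta_0,\rho>0$ with the following property. Suppose that $\delta\leq\delta_0$, that the $5\delta$-neighborhoods of the cylinders of two distinct pairs meet in a set of diameter at most $\Delta_0$, and that $\norm h\geq10\pi\sinh\rho$ for all $(H,Y)\in\mathcal Q$ and $h\in H\setminus\{1\}$. Then $\bar G$ acts on a $\delta_1$-hyperbolic length space $\bar X$, there is an equivariant $1$-Lipschitz map $X\to\bar X$, and the following hold.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item Each pair $(H,Y)$ determines equivariantly a point $v\in\bar X$, called an \emph{apex}, with $\Stab(v)=\pi(E)\cong E/H$. Let $q_v\colon\Stab(v)\to\D_n$ be the natural map. An element sent by $q_v$ to a non-trivial rotation is a \emph{strict rotation at $v$}. It fixes no other apex, and every elliptic subgroup containing it fixes $v$.
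\item Non-trivial elements of $\ker\pi$ move each point of $X$ by at least $\rho/5$, and $\pi$ is injective on elliptic subgroups. An elliptic subgroup of $\bar G$ is the image of an elliptic subgroup of $G$ if and only if it contains no strict rotation. A finitely generated parabolic subgroup of $\bar G$ is the isomorphic image of a parabolic subgroup of $G$.
\item Let $F_1,F_2\leq G$ be elliptic and suppose that $\bar h\in\bar G$ conjugates $\pi(F_1)$ into $\pi(F_2)$. The resulting map $F_1\to F_2$ is the conjugation by some $h\in G$. If $\bar h$ is loxodromic and $\pi(F_1)$ fixes no apex, then $h$ can be chosen loxodromic.
\item Every loxodromic subgroup of $\bar G$ has an elliptic normal subgroup with quotient $\Z$ or $\D_\infty$. If all pairs have order at least $3$, then $\bar G$ is non-elementary.
\item Put $C_0=\pi\sinh(420\delta_1)$ and $\kappa=\delta_1/(\pi\sinh(10\delta_1))$. Then
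\[
A(\bar G,\bar X,420\delta_1)\leq A(G,X,C_0)+420\delta_1,\qquad \inj(\bar G,\bar X)\geq\min\{\kappa\ell,\delta_1\},
\]
where $\ell$ is the infimum of $\norm g^\infty$ over the loxodromic $g\in G$ stabilizing no cylinder of $\mathcal Q$.
\end{enumerate}
\end{theo}

The references in \cite{Cou} are Theorem~4.8, Proposition~4.16 and Remark~4.18 for (S1); Theorem~4.8, Lemma~4.29 and Propositions~4.33 and~4.43 for (S2); Proposition~4.30 for (S3); statements 4.25 to~4.27 for (S4); and Propositions~4.50 and~4.51 for (S5). All of them precede Section~4.7.2 of that paper, where the algebraic and divisibility assumptions are introduced.

\subsection{Towers and dates}

Until the end of Section~\ref{sec:chains}, the pair $(G,X)$ is as in Theorem~\ref{acyl}, the integer $M$ is as in Section~\ref{sec:germs}, and $n\geq3$ is admissible.

\begin{defi}
A \emph{tower} is a sequence of actions $(G_0,X_0),\dots,(G_k,X_k)$ of the following kind. We have $G_0=G$, and $X_0$ is a rescaled copy of $X$. Each further term comes from the previous one by rescaling the space, and then either doing nothing or applying Theorem~\ref{sc} to a family in which every $H$ is generated by the $n$-th power of a primitive element.
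\end{defi}

We fix a tower. A step in which nothing is done satisfies (S1)--(S4), with no apex. A \emph{lift} of an elliptic subgroup $F\leq G_k$ is an elliptic subgroup of some $G_j$ which maps onto $F$, necessarily isomorphically. Iterating (S3) gives the following fact.
\begin{quote}
$(\ast)$\quad If $F_1,F_2\leq G_j$ are elliptic and $h\in G_k$ conjugates the image of $F_1$ into that of $F_2$, then the resulting map $F_1\to F_2$ is a conjugation in $G_j$.
\end{quote}
In particular two lifts of $F$ in $G_j$ are conjugate, compatibly with their maps to $F$.

\begin{defi}
The \emph{date} $\tau(F)$ of an elliptic subgroup $F$ is the least $j$ such that $F$ has a lift in $G_j$. For an elliptic element $x$ we put $\tau(x)=\tau(\gp x)$. We call $F$ \emph{tame} if $\tau(F)>0$, or if its lifts in $G_0$ are germs.
\end{defi}

By $(\ast)$, the date and tameness are unchanged under conjugation and under passing to lifts or images. If $\tau(F)=j>0$, then a lift of $F$ in $G_j$ contains a strict rotation. This lift fixes exactly one apex $v$, so its normalizer lies in $\Stab(v)$. By (S1) and (S2), for an apex $v\in X_j$ and a subgroup $F'\leq\Stab(v)$,
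\begin{equation}\label{date}
\tau(F')=j\quad\Longleftrightarrow\quad q_v(F')\text{ contains a non-trivial rotation.}
\end{equation}
Tame subgroups are finite, and those of date $0$ have at most $M$ elements.

\begin{lemm}\label{tame}
Germs of $G_k$, subgroups of apex stabilizers, and subgroups of tame subgroups are tame.
\end{lemm}

\begin{proof}
Let $F\leq G_j$ be elliptic, with image $\bar F$ in $G_{j+1}$. We claim that $F$ is a germ if $\bar F$ fixes an apex or is a germ.

Suppose that $\bar F\leq\Stab(v)=\pi(E)$. By (S2), the group $q_v(\bar F)$ is trivial or generated by a reflection. So $\bar F$ is the image of a finite subgroup of $E$. This subgroup is a germ, and it is conjugate to $F$.

Suppose that $\bar F$ is a germ. By (S3), either $O^2(F)$ is normalized by a loxodromic element, or its image fixes an apex. In the second case $O^2(F)$ is a germ by the above. Since $O^2(O^2(F))=O^2(F)$, the claim holds in both cases.

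Repeated use of the claim gives the first two assertions. The third follows, since a tame subgroup lifts to a germ of $G_0$ or to a subgroup of an apex stabilizer.
\end{proof}

\subsection{Structure of elementary subgroups}

The arguments of this subsection adapt those of \cite[Sections~4.6 and~4.7.2]{Cou} to our hypotheses.

\begin{lemm}\label{vc}
The group $G_k$ has no finitely generated parabolic subgroup, and its loxodromic subgroups are virtually cyclic.
\end{lemm}

\begin{proof}
We use induction on $k$. The first assertion follows from (S2). By (S4) it remains to see that an elliptic subgroup $C$ normalized by a loxodromic element is finite. This is clear if $C$ fixes an apex. Otherwise $C$ has a lift in $G_{k-1}$, which by (S3) is normalized by a loxodromic element. This lift lies in a loxodromic subgroup, so it is finite.
\end{proof}

\begin{lemm}\label{theta}
Let $E\leq G_k$ be loxodromic with maximal finite normal subgroup $C$, and let $C_j$ be a lift of $C$ in $G_j$. The isomorphism $C\to C_j$ extends to a homomorphism $\theta\colon E\to G_j$.
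\end{lemm}

\begin{proof}
If $E=C\rtimes\Z$, apply $(\ast)$. Otherwise $E$ is the amalgam over $C$ of two groups containing $C$ with index two. So it suffices to prove the following, by induction on $k-j$: if $C\leq A\leq G_k$ are finite, $[A:C]\leq2$, and $C_j$ lifts $C$, then $C\to C_j$ extends to $A$. There is nothing to prove if $k=j$.

Let $k>j$, and suppose that $A$ contains a strict rotation at $v$. The group $q_v(C)$ is trivial or generated by a reflection. Hence $q_v(A)=q_v(C)\times\gp{\mathbf z}$, where $\mathbf z$ is the rotation of order two. Multiplying the elements of $A\setminus C$ by a central half-turn defines a homomorphism $A\to\Stab(v)$. It is the identity on $C$, and its image contains no strict rotation. Replacing $A$ by this image, we may assume that $A$ has a lift in $G_{k-1}$. By $(\ast)$, we get a homomorphism $A\to G_{k-1}$ extending the natural isomorphism from $C$ to the image of $C_j$. We conclude by induction.
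\end{proof}

We say that a group \emph{satisfies} (L) if $x^n=1$ for all $x$ and, when $n$ is even, $x^{n/2}$ is central for all $x$. For a group $F$, let $R(F)$ be the intersection of the kernels of all homomorphisms $F\to\D_n$. Any homomorphism $F\to F'$ maps $R(F)$ into $R(F')$.

\begin{prop}\label{structure}
Let $E\leq G_k$ be loxodromic with maximal finite normal subgroup $C$, and let $g$ be primitive in $E$.
\begin{enumerate}
\item If $n$ is odd, then $E=E^+$. If $n$ is even, then $g^{n/2}$ is centralized by $E^+$ and inverted by the elements of $E\setminus E^+$.
\item The subgroup $\gp{g^n}$ is normal in $E$ and independent of $g$. The quotient $\bar E=E/\gp{g^n}$ satisfies \textup{(L)}.
\item $R(\bar E)$ is the image of a subgroup of $C$ of date $0$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$. Thus every apex stabilizer $V$ in $G_1,\dots,G_k$ satisfies (L), and $R(V)$ has date $0$. An involution of $G_0$ generates a germ. So if $n$ is odd, neither $G_0$ nor these stabilizers contain an involution. Then $G_k$ has none, and $E=E^+$.

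We claim that there is a homomorphism from $E$ to a group $\mathbf E$ satisfying (L) which is injective on $C$. Let $j=\tau(C)$ and take $\theta\colon E\to G_j$ from Lemma~\ref{theta}. If $j>0$, then $\theta(E)$ normalizes $C_j$, so it lies in an apex stabilizer. We take the latter for $\mathbf E$.

If $j=0$, then $\theta(C)$ is a germ by Lemma~\ref{tame}. Put $n'=n$ if $n$ is odd and $n'=n/2$ otherwise, so that $e(G,X)$ divides $n'$. For $x\in E$ and $c\in C$, the element $x^{-n'}(xc)^{n'}$ of $C$ is killed by $\theta$ (Lemma~\ref{local}). Hence
\[
(xc)^{n'}=x^{n'}.
\]
Since the conjugates of $g$ lie in $g^{\pm1}C$, the subgroup $\gp{g^{n'}}$ is normal. It contains the $n'$-th power of each element of $E^+$. Let $x\in E\setminus E^+$. Then $n'$ is even, so $x^{n'}\in C$. Moreover $\theta(\gp{C,x})$ is a germ, so $\theta(x)^{n'}=1$, and therefore $x^{n'}=1$. Thus $\mathbf E=E/\gp{g^{n'}}$ has exponent dividing $n'$. This proves the claim.

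Now $E$ embeds in $E/C\times\mathbf E$. The second coordinate of $g^n$ is trivial. For even $n$, that of $g^{n/2}$ is central of order at most two. This gives (i) and the first part of (ii). The group $\bar E$ embeds in $\Z_n\times\mathbf E$ if $n$ is odd, and in $\D_n\times\mathbf E$ if $8$ divides $n$. So it satisfies (L).

Identify $C$ with its image in $\bar E$. As $\bar E/C$ embeds in $\D_n$, we have $R(\bar E)\leq C$. This proves (iii) if $j=0$. If $j>0$, then $\theta$ factors through $\bar E$. Hence $R(\bar E)$ has a lift contained in $R(\mathbf E)$, which has date $0$.
\end{proof}

Consequently, for every tame subgroup $F$,
\begin{equation}\label{residual}
R(F)\text{ has date $0$, and so has at most $M$ elements.}
\end{equation}
Moreover a subgroup of positive date has exponent dividing $n$.

\subsection{An invariant character}

Here we assume that $n$ is even, and we put $d=M!$.

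\begin{prop}\label{character}
There are conjugation-invariant functions $\psi_j$, defined on the union of the tame subgroups of $G_j$ and compatible with the maps $G_j\to G_{j+1}$, such that
\begin{enumerate}
\item the restriction of $\psi_j$ to a tame subgroup is the character of a unitary representation of degree $d$;
\item $\psi_j$ vanishes on non-trivial elements of date $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi_0(1)=d$ and $\psi_0=0$ elsewhere. On each germ this is a multiple of the regular character.

Assume that $\psi_j$ has been built. Let $v\in X_{j+1}$ be an apex, with $\Stab(v)=E/\gp{g^n}$. The finite subgroups of $E$ are tame. There is a representation $\sigma\colon E\to U(d)$ whose trace is $\psi_j$ on elements of finite order. Indeed, if $E=C\rtimes\gp g$, the representation of $C$ with character $\psi_j$ is equivalent to its twist by $g$, and we send $g$ to a unitary intertwiner. If $E=A*_CB$ with $[A:C]=[B:C]=2$, the representations of $A$ and $B$ with character $\psi_j$ agree on $C$ after a unitary conjugation. In this case we choose $g=ab$ with $a\in A\setminus C$ and $b\in B\setminus C$.

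We modify $\sigma$ so as to kill $g^n$. Define $f$ on the unit circle by
\[
f(\exp(is))=\exp(-is/n)\quad\text{for } -\pi<s<\pi,\qquad f(-1)=1 .
\]
Then $f(\lambda^{-1})=f(\lambda)^{-1}$ and $f(\lambda)^{2n}=\lambda^{-2}$ for every $\lambda$, including $\lambda=-1$. Let $u=f(\sigma(g^{n/2}))$, so that $u^{2n}=\sigma(g)^{-n}$. By Proposition~\ref{structure}(i), the matrix $u$ is centralized by $\sigma(E^+)$ and inverted by $\sigma(E\setminus E^+)$.

In the first case let $\sigma'=\sigma$ on $C$ and $\sigma'(g)=\sigma(g)u^2$. In the second let $\sigma'=\sigma$ on $A$ and $\sigma'=u^{-1}\sigma u$ on $B$. These agree on $C$, and again $\sigma'(g)=\sigma(g)u^2$. In both cases $\sigma'(g^n)=1$. So $\sigma'$ is a representation of $\Stab(v)$, and its trace is still $\psi_j$ on the elements of finite order of $E$.

Make this construction for one apex $v$ in each orbit. On strict rotations at $v$, let $\psi_{j+1}$ be the trace of $\sigma'$, and extend by conjugation. This is consistent because a strict rotation fixes a single apex. Any other element of a tame subgroup has an elliptic preimage in $G_j$, and we give it the value of $\psi_j$ there. By $(\ast)$ this is well defined and invariant. On $\Stab(v)$ the function $\psi_{j+1}$ is then the character of $\sigma'$. A tame subgroup of $G_{j+1}$ either lifts to $G_j$ or fixes an apex, whence (i). Point (ii) is inherited from $\psi_0$.
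\end{proof}

We call an element $x$ of a tame subgroup of $G_j$ \emph{neutral} if $\psi_j(x)=d$. A \emph{neutral subgroup} is a tame subgroup all of whose elements are neutral. These notions are preserved by conjugation, lifts and images. In a tame subgroup $F$, the neutral elements form the kernel of a representation, hence a normal subgroup. By \eqref{residual} and Proposition~\ref{character}(ii),
\begin{equation}\label{separate}
\text{the only neutral element of $R(F)$ is the identity.}
\end{equation}

\section{Chains}\label{sec:chains}

Given $g_0,h\in G_k$, put $g_i=h^ig_0h^{-i}$ for $i\geq0$. Following Lysenok \cite{Ly96}, we call $(g_0,\dots,g_m)$ a \emph{chain} of length $m$. The element $h$ is part of the data. A chain generating a finite group $P$ is \emph{closed} if $g_i\in P$ for all $i\geq0$, that is, if $h$ normalizes $P$. This holds if an initial segment is closed, in particular if $g_l\in\gp{g_0,\dots,g_{l-1}}$ for some $l\leq m$. Our aim is to show that long chains generating tame subgroups are closed.

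\subsection{Chains which are not closed}

\begin{lemm}\label{derived}
Let $(g_0,\dots,g_m)$ generate a finite group $P$. Let $g_0'\in g_l\gp{g_0,\dots,g_{l-1}}$ and $g_i'=h^ig_0'h^{-i}$. If $(g_0',\dots,g'_{m'})$ is closed for some $m'\leq m-l$, then so is $(g_0,\dots,g_m)$.
\end{lemm}

\begin{proof}
All the $g_i'$ lie in $P$, and $g_{i+l}\in g_i'\gp{g_i,\dots,g_{i+l-1}}$. Use induction on $i$.
\end{proof}

We shall use the elements
\[
u_i=g_{i+3}\,g_{i+2}^{-1}\,g_i\,g_{i+1}^{-1}=h^2y_ih^{-2}y_i^{-1},\qquad\text{where } y_i=hg_ih^{-1}g_i^{-1}.
\]
In a dihedral group, squares and commutators are rotations. Hence $u_i\in R(F)$ for every group $F$ containing $g_0$ and $h$. This observation is due to Lysenok; see \cite[Proposition~3.15]{Cou}.

\begin{lemm}\label{ends}
Let $(g_0,\dots,g_l)$ be a chain with $l\geq M+3$, and $T$ a subgroup normalized by $h$. Assume that $W=\gp{T,g_0,\dots,g_l}$ is tame and that the chain is not closed. Then $n$ is even, and with $t=\tau(W)$ we have
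\[
\tau(g_0g_l)=\tau(g_0g_lg_1)=t,\qquad \tau(g_1)<t .
\]
\end{lemm}

\begin{proof}
The elements $g_0,\dots,g_l$ are distinct, so $|W|>M$ and $t>0$. Put $W_0=\gp{T,g_0,\dots,g_{l-1}}$. Replace $W$ by a lift in $G_t$, which fixes an apex $v$. Using $(\ast)$, replace $h$ by an element of $G_t$ inducing the same map $W_0\to W$.

Suppose that $h$ fixes $v$. Then $u_0,\dots,u_M$ lie in $R(\Stab(v))$. By \eqref{residual} two of them coincide, say $u_i=u_{i'}$ with $i<i'$. This gives $g_{i'+3}\in\gp{g_0,\dots,g_{i'+2}}$, so the original chain is closed, a contradiction.

Thus $hv\neq v$. Each of $W_0$ and $hW_0h^{-1}$ fixes two apices, so neither contains a strict rotation. They generate $W$, which contains one. Their images under $q_v$ are therefore generated by two distinct reflections. In particular $n$ is even, by Proposition~\ref{structure}(i). The group $T$ and the elements $g_1,\dots,g_{l-1}$ lie in both subgroups, so $q_v$ kills them. Hence $q_v(g_0)$ and $q_v(g_l)$ are the two reflections. We conclude with \eqref{date}.
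\end{proof}

\subsection{Neutral chains}

In this subsection $n$ is even, hence divisible by $8$. Let $\mathbf r$ generate the rotations of $\D_n$, and let $\mathbf z=\mathbf r^{n/2}$.

\begin{lemm}[Central twist]\label{twist}
Let $v$ be an apex and $b,c\in\Stab(v)$ neutral elements generating a nilpotent group of class at most two. Assume that $q_v(b)$ is a reflection and $q_v(c)=1$. There is a neutral element $\zeta$ in the center of $\Stab(v)$ such that $q_v(\zeta)=\mathbf z$, the element $b\zeta$ is conjugate to $b$, and $bc\zeta$ is conjugate to $bc$.
\end{lemm}

\begin{proof}
For $x\in\D_n$, let $\bar x$ be its class in the vector space $\D_n/\gp{\mathbf r^2}=\F_2^2$. A commutator $[x,y]$ has the form $\mathbf r^{2i}$, with $i$ odd exactly when $\bar x$ and $\bar y$ are linearly independent. Therefore
\begin{equation}\label{triple}
\big[w,[x,y]^{n/8}\big]=
\begin{cases}
\mathbf z & \text{if $w$ is a reflection and $\bar x,\bar y$ are independent,}\\
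1 & \text{otherwise.}
\end{cases}
\end{equation}
Choose $s\in\Stab(v)$ with $q_v(s)=\mathbf r$, and put
\[
\zeta=\big[b,[bc,s]^{n/8}\big],\qquad \zeta'=\big[bc,[b,s]^{n/8}\big].
\]
Both elements are neutral. By construction $b\zeta$ is conjugate to $b$, and $bc\zeta'$ to $bc$. By \eqref{triple} we have $q_v(\zeta)=\mathbf z$.

Let $\phi\colon\Stab(v)\to\D_n$ be any homomorphism, and put $x=\phi(b)$ and $y=\phi(bc)$. If $\bar x$ and $\bar y$ were independent, one of $x,y$ would be a reflection, and \eqref{triple} would contradict the bound on the nilpotency class. So $\bar x=0$, or $\bar y=0$, or $\bar x=\bar y$. In each case \eqref{triple} shows that $\phi(\zeta)=\phi(\zeta')$, and this element is central in $\D_n$. Hence $\zeta^{-1}\zeta'$ and the commutators $[\zeta,w]$, for $w\in\Stab(v)$, lie in $R(\Stab(v))$. They are neutral, so they are trivial by \eqref{separate}.
\end{proof}

From now on $L=M+4$.

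\begin{prop}\label{key}
Let $(g_0,\dots,g_L)$ be a chain and $T$ a subgroup normalized by $h$. Assume that $W=\gp{T,g_0,\dots,g_L}$ is neutral and that $[W,W]\leq T\leq Z(W)$. Then the chain is closed.
\end{prop}

\begin{proof}
Suppose not. Put
\[
A=\gp{T,g_0,\dots,g_{L-1}},\qquad t=\tau(A),\qquad a=g_0g_{L-1},\qquad b=g_L,\qquad c=g_1 .
\]
The element $b$ is conjugate to $c$, and $bc$ is conjugate to $cb=hah^{-1}$. With Lemma~\ref{ends} applied to $A$, we see that
\begin{enumerate}[label=(\alph*)]
\item $W=\gp{A,b}$ is neutral, $a,c\in A$, and $[W,W]\leq A\cap Z(W)$;
\item $A$, $a$, $ac$ and $bc$ have date $t$, while $b$ and $c$ have date less than $t$.
\end{enumerate}
We now forget the chain. Let $j$ be minimal such that $G_j$ contains data $(A,a,b,c)$ satisfying (a) and (b). These conditions pass to lifts of $W$, so $\tau(W)=j\geq t>0$. Thus $W$ fixes an apex $v\in X_j$, and $q_v(W)$ contains a non-trivial rotation. We use \eqref{date} in both cases below.

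\emph{Case 1: $j=t$.} Both $q_v(a)$ and $q_v(ac)$ are rotations, hence so is $q_v(c)$. It is trivial, since $\tau(c)<t$. Then $q_v(b)=q_v(bc)$, contrary to $\tau(b)<t=\tau(bc)$.

\emph{Case 2: $j>t$.} None of $A$, $\gp b$ and $\gp{bc}$ contains a strict rotation. So $q_v(A)=\gp x$ and $q_v(b)=y$, where $x$ and $y$ are distinct reflections. Since $bc$ is not a strict rotation, $q_v(c)\neq x$, hence $q_v(c)=1$. The rotation $[x,y]=(xy)^2$ lies in $q_v(A)$, so it is trivial. Therefore $y=x\mathbf z$.

Let $\zeta$ be given by Lemma~\ref{twist}, and put $b'=b\zeta$ and $W'=\gp{A,b'}$. Because $\zeta$ is neutral and central in $\Stab(v)$, the data $(A,a,b',c)$ satisfy (a). Because $b'$ and $b'c$ are conjugate to $b$ and $bc$, they satisfy (b). But $q_v(W')=\gp x$, so $W'$ lifts to $G_{j-1}$. This contradicts the choice of $j$.
\end{proof}

\begin{prop}\label{neutral}
A chain of length $2L+3$ generating a neutral subgroup $P$ is closed.
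\end{prop}

\begin{proof}
By \eqref{separate} the group $P$ embeds in a power of $\D_n$, so $P'=[P,P]$ is abelian. Let
\[
T=\{x : h^ixh^{-i}\in P'\text{ for all } i\geq0\}.
\]
This is a finite abelian group normalized by $h$. Proposition~\ref{key}, applied to chains in $P'$ with the trivial subgroup, shows that $x\in T$ as soon as $h^ixh^{-i}\in P'$ for $0\leq i\leq L$. This has two consequences. First, $T$ contains the derived subgroup of $\gp{g_0,\dots,g_{L+3}}$. Second, $g_0$ normalizes $T$, since $g_0,\dots,g_L$ normalize $P'$.

We claim that $u_0$ centralizes $T$. We may assume that $T\neq1$. Being neutral, $T$ then has positive date $j$. By $(\ast)$, the elements $g_0$ and $h$ act on a lift of $T$ in $G_j$ as two elements of its normalizer, which lies in an apex stabilizer $V$. So $u_0$ acts as an element $u\in R(V)$. The commutator of $u$ with a neutral element of $V$ is neutral and lies in $R(V)$, hence is trivial. This proves the claim.

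All the $u_i$ therefore centralize $T$. The subgroup $W=\gp{T,u_0,\dots,u_L}$ of $P$ satisfies $[W,W]\leq T\leq Z(W)$. By Proposition~\ref{key} the chain $(u_0,\dots,u_L)$ is closed. We conclude with Lemma~\ref{derived}.
\end{proof}

\subsection{The $\nu$-invariant}

We return to an arbitrary admissible $n$. Recall that $d=M!$, and put
\[
m_0=2M+11+\lceil d^3\log_2n\rceil,\qquad \nu_0=\max\{m_0,\nu(G,X)\}+2 .
\]
These numbers do not depend on the tower.

\begin{prop}\label{closed}
A chain of length at least $m_0$ generating a tame subgroup $P$ is closed.
\end{prop}

\begin{proof}
By Lemma~\ref{ends} we may assume that $n$ is even and $\tau(P)>0$. Then $P$ has exponent dividing $n$. Let $\sigma\colon P\to U(d)$ be a representation with character $\psi_k$. A classical argument of Burnside gives $|\sigma(P)|\leq n^{d^3}$. Indeed, choose in $\sigma(P)$ a basis of its linear span. An element $x\in\sigma(P)$ is determined by the traces of $xy^{-1}$, where $y$ runs over this basis. There are at most $d^2$ such traces, and each takes at most $n^d$ values.

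It follows that $\sigma(g_l)\in\sigma(\gp{g_0,\dots,g_{l-1}})$ for some $l\leq d^3\log_2n$. So the coset $g_l\gp{g_0,\dots,g_{l-1}}$ contains a neutral element $g_0'$. As $2L+3=2M+11$, the chain $(g_0',\dots,g'_{2L+3})$ generates a neutral subgroup of $P$. Apply Proposition~\ref{neutral} and Lemma~\ref{derived}.
\end{proof}

\begin{prop}\label{nu}
In every tower, $\nu(G_k,X_k)\leq\nu_0$.
\end{prop}

\begin{proof}
Let $m=\nu_0-2$. Consider a chain with $h$ loxodromic, write $P_i=\gp{g_0,\dots,g_i}$, and assume that $P_{m+2}$ is elementary. If $P_{m+1}$ is loxodromic, then $P_{m+1}$ and $hP_{m+1}h^{-1}$ have the same two limit points. Both $g_0$ and $h$ preserve this pair, so $\gp{g_0,h}$ is elementary.

Otherwise $P_{m+1}$ is elliptic, by Lemma~\ref{vc}. We claim that $P_m$ is tame. This is clear if $\tau(P_{m+1})>0$. If not, lift $P_{m+1}$ to $G_0$ and apply (S3) at each step to the conjugation $P_m\to P_{m+1}$. If some lift of $P_m$ fixes an apex, then $P_m$ is tame. In the remaining case the conjugation is realized in $G_0$ by a loxodromic element. Since $m\geq\nu(G,X)$, the lift of $P_m$ then lies in a loxodromic subgroup, so it is a germ. This proves the claim.

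By Proposition~\ref{closed}, the element $h$ normalizes the finite group $P_m$. Hence $\gp{g_0,h}$ is elementary.
\end{proof}

\section{Periodic groups}\label{sec:periodic}

\subsection{Induction step}

Let $(G,X)$ and $r$ be as in Theorem~\ref{acyl}, and let $\delta$ be a hyperbolicity constant for $X$. The choice of parameters follows \cite[Section~5.1]{Cou}, except that $\nu_0$ now depends on $n$. Fix $\lambda>0$, independent of $n$, with
\[
\lambda\delta\leq\delta_1,\qquad \lambda A(G,X,420\delta)\leq C_0,\qquad 2\lambda r\leq\rho/5 .
\]
Let $X_0=\lambda X$ and
\[
A_0=(\nu_0+5)C_0,\qquad
\epsilon=\min\Big\{\frac12,\frac{\delta_0}{\delta_1},\frac{\Delta_0}{A_0},\frac{C_0}{A_0}\Big\},\qquad
\iota=\min\{\inj(G,X_0),\,2\kappa\epsilon\delta_1\}.
\]
Since $\nu_0=O(\log n)$, both $1/\epsilon$ and $1/\iota$ are $O(\log n)$. So every large admissible $n$ satisfies
\begin{equation}\label{large}
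n\epsilon\iota\geq10\pi\sinh\rho .
\end{equation}
We fix such an $n\geq3$. Call a tower \emph{controlled} if each $X_j$ is $\delta_1$-hyperbolic, with $A(G_j,X_j,420\delta_1)\leq A_0$ and $\inj(G_j,X_j)\geq\iota$. Note that $C_0\geq444\delta_1$ and $\kappa<1$. By \eqref{margulis}, the tower reduced to $(G,X_0)$ is controlled.

\begin{prop}\label{step}
A controlled tower ending with $(G_k,X_k)$ extends to a controlled tower ending with $(G_{k+1},X_{k+1})$, in which the map $X_k\to X_{k+1}$ is $\epsilon$-Lipschitz.
\end{prop}

\begin{proof}
Let $\mathcal Q$ consist of the pairs $(\gp{g^n},Y_g)$, where $g\in G_k$ is primitive with $\norm g\leq10\delta_1$ in $X_k$, and $Y_g$ is its cylinder. We consider this family in the space $\epsilon X_k$, which is $\epsilon\delta_1$-hyperbolic. By \eqref{margulis} and Proposition~\ref{nu},
\begin{equation}\label{Aest}
A(G_k,\epsilon X_k,C_0)+420\delta_1\leq(\nu_0+3)C_0+\epsilon A_0+444\delta_1\leq A_0 .
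\end{equation}
A loxodromic element stabilizing no cylinder of $\mathcal Q$ has stable length at least $2\epsilon\delta_1$ in $\epsilon X_k$. So if $\mathcal Q$ is empty, we can take $G_{k+1}=G_k$ and $X_{k+1}=\epsilon X_k$.

Otherwise we check the hypotheses of Theorem~\ref{sc}. Lemma~\ref{vc} and Proposition~\ref{structure} provide the algebraic ones, the central half-turn being the image of $g^{n/2}$. By Proposition~\ref{structure}(ii), two elements defining distinct pairs generate a non-elementary subgroup. In $X_k$ they move the points of the $5\delta_1$-neighborhoods of their cylinders by at most $85\delta_1$. After rescaling, the intersection of these neighborhoods therefore has diameter at most $\epsilon A_0\leq\Delta_0$. The bound on translation lengths is \eqref{large}.

So the theorem yields $(G_{k+1},X_{k+1})$. By (S5) and \eqref{Aest} we have $A(G_{k+1},X_{k+1},420\delta_1)\leq A_0$ and $\inj(G_{k+1},X_{k+1})\geq2\kappa\epsilon\delta_1\geq\iota$.
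\end{proof}

\subsection{Construction of periodic groups}

\begin{proof}[Proof of Theorem~\ref{acyl}]
Iterate Proposition~\ref{step}, and let $Q=G/K$ be the direct limit of the groups $G_k$. Points (i) and (v) follow from (S2) and the choice of $\lambda$. Only $n$-th powers have been killed, so $K\leq G^n$.

Let $g\in G$. Its stable length in $X_k$ tends to zero, hence is eventually smaller than $\iota$. By Lemma~\ref{vc} its image in $G_k$ is then elliptic. If this image has date $0$, it comes from an elliptic element of $G$. Otherwise its order divides $n$. This proves (ii).

Each $G_k$ contains a loxodromic element, which later becomes elliptic. So infinitely many steps are proper quotients, and $K$ is not the normal closure of a finite set. Each of these steps creates strict rotations with a new positive date. Elements with different dates are not conjugate in any $G_k$, hence not in $Q$. This gives (iii) and (iv).
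\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be a Cayley graph of $G$. The action is acylindrical, and the elliptic subgroups are the finite ones, which have bounded order. Moreover $e(G,X)$ divides $e$. Take $r$ larger than the lengths of the elements of $S$.

Let $n$ be a large multiple of $p(e)$ which is odd or divisible by $8$. Then $n$ is admissible, and Theorem~\ref{acyl} gives an infinite quotient $G/K$ in which $S$ embeds. The orders of elliptic elements divide $e$, so $G/K$ has exponent dividing $n$. Since $K\leq G^n$, we get $K=G^n$.

In the remaining case $e$ is odd and $8$ does not divide $n$. The odd part $n'$ of $n$ is then a multiple of $e$ with $n'\geq n/4$. The previous case applies to $n'$, and $G/G^n$ maps onto $G/G^{n'}$.
\end{proof}

\subsection{Examples}

We turn to Theorem~\ref{sharp}. If $s$ is an involution inverting an element $y$, then $y^{n/2}$ commutes with $s$ in $G/G^n$. This can create conjugations between finite subgroups that do not exist in $G$. We arrange for them to produce an automorphism which is incompatible with the exponent.

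\begin{prop}\label{example}
Let $m\geq4$ be a power of $2$. There is a finitely generated virtually free group $\Gamma$, with $e(\Gamma)$ dividing $m$, and an involution of $\Gamma$ which lies in $\Gamma^n$ for every odd multiple $n$ of $m$.
\end{prop}

\begin{proof}
\emph{The group.} Let $\mathcal O=\F_2[y]/((y+1)^{m-1})$. In this ring $y^m=1$, and $y^{m/2}\neq1$ because $m/2<m-1$. Let $C$ be the free $\mathcal O$-module with basis $c_1,\dots,c_{m-1}$. The group $\D_\infty=\gp{y,s\mid s^2,(sy)^2}$ acts on $C$: the element $y$ by multiplication, and $s$ by applying the automorphism $y\mapsto y^{-1}$ of $\mathcal O$ to each coordinate. Put $E=C\rtimes\D_\infty$.

The quotient $E/\gp{y^m}$ has exponent $m$. Indeed $\sum_{j=0}^{m-1}y^{ij}=(y^i+1)^{m-1}=0$ in $\mathcal O$ for every $i$, and elements outside $C\gp y$ have order at most $4$.

Put $c_m=c_m'=s$, and $c_i'=y^{m/2}c_iy^{-m/2}$ for $i<m$. The subgroups
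\[
F=\gp{c_1,\dots,c_m},\qquad F'=\gp{c_1',\dots,c_m'}
\]
are elementary abelian of rank $m$, and $F\cap F'\cap C=1$. With indices taken modulo $m$, let
\[
\Gamma=\gp{E,t\mid tc_i't^{-1}=c_{i+1},\ 1\leq i\leq m}.
\]
As an HNN extension of a virtually cyclic group over a finite subgroup, $\Gamma$ is virtually free.

\emph{The collapse.} Let $n$ be an odd multiple of $m$. In $\Gamma/\Gamma^n$ the element $z=y^{n/2}$ commutes with $s$ and acts on the image of $C$ as $y^{m/2}$. So $zc_iz^{-1}=c_i'$ for all $i$, and $u=tz$ conjugates $c_i$ to $c_{i+1}$. Therefore
\[
1=(c_1u)^n=(c_1\cdots c_m)^{n/m}u^n=c_1\cdots c_m\qquad\text{in }\Gamma/\Gamma^n .
\]

\emph{The local exponent.} Let $K\leq\Gamma$ be finite, $\gamma\in N_\Gamma(K)$ and $f\in K$. By Lemma~\ref{local} we must show that $(\gamma f)^m=\gamma^m$. If $\gamma$ is elliptic on the Bass--Serre tree, then $K\gp\gamma$ fixes a vertex, so we may assume that it lies in $E$. The element $\gamma^{-m}(\gamma f)^m$ then belongs to $K\cap\gp{y^m}=1$.

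Suppose that $\gamma$ is loxodromic. It preserves the subtree fixed by $K$, so $K$ fixes its axis pointwise. In particular $K$ is conjugate into $F$, and it suffices to show that $\gamma$ centralizes $K$. We may assume that $|K|\geq4$.

Let $\Z$ act on $\F_2^m$ through the cyclic shift $\alpha$ of the standard basis $(\mathbf e_i)$. There is a homomorphism $\Lambda\colon\Gamma\to\F_2^m\rtimes\Z$ which kills $y$, sends $c_i$ and $c_i'$ to $\mathbf e_i$, and sends $t$ to the generator of $\Z$. It embeds $K$ in $\F_2^m$. If $\Lambda(\gamma)\in\F_2^m$, then $\gamma$ centralizes $K$, as required.

Assume that $\Lambda(\gamma)\notin\F_2^m$. Define the height of a vertex $\beta E$ as the image of $\beta$ in $\Z$. Along the suitably oriented axis, the height goes from $-\infty$ to $+\infty$ by steps $\pm1$. Given $i\in\Z$, let $\beta E$ be the vertex preceding the first one of height $i+1$. It has height $i$, and its neighbors on the axis have heights $i-1$ and $i+1$. So we can choose $\beta$ such that $K_0=\beta^{-1}K\beta$ lies in $F$, while $xK_0x^{-1}\leq F'$ for some $x\in E$.

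We claim that $K_0\leq C$. If not, the image of $x$ in $\D_\infty$ commutes with $s$. Then $x$ lies in $C\gp s$ and centralizes $F\cap C$. Hence $K_0\cap C\leq F\cap F'\cap C=1$, contrary to $|K_0|\geq4$. The claim shows that the last coordinate vanishes on $\Lambda(K_0)=\alpha^{-i}\Lambda(K)$. As $i$ is arbitrary, $\Lambda(K)$ is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
If $4$ divides $e$, let $\Gamma$ be the group of Proposition~\ref{example}, where $m$ is the largest power of $2$ dividing $e$, and put $p=2e$. Otherwise let $\Gamma=\Z$ and $p=e$. The group $\Gamma_e=\Gamma*\Z_e$ is virtually free and non-elementary. Free factors are malnormal, so $e(\Gamma_e)=e$.

Let $\Omega$ be a finite set of representatives of the conjugacy classes of non-trivial torsion elements of $\Gamma_e$. If $p$ does not divide $n$, then $\Gamma_e^n$ meets $\Omega$. Indeed either $e$ does not divide $n$, and we use the factor $\Z_e$, or $n$ is an odd multiple of $m$, and we use Proposition~\ref{example}. It remains to embed $\Gamma_e$ in a hyperbolic group of local exponent $e$ which is the normal closure of each element of $\Omega$.

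Let $G'=\Gamma_e*\gp a$ with $a$ of infinite order, so that $e(G')=e$. Let $S$ be a finite generating set of $\Gamma_e$ with $1\notin S$, and $J$ a large integer. For each $x\in\Omega$ we choose the relators
\begin{align*}
&s\,a^{k_0}\,x\,a^{k_1}\cdots x\,a^{k_J}\quad\text{with }\textstyle\sum k_i=0,\quad\text{one for each } s\in S,\\
&x\,a^{k_0}\,x\,a^{k_1}\cdots x\,a^{k_J}\quad\text{with }\textstyle\sum k_i=1 .
\end{align*}
We require that the exponents be non-zero and that no absolute value occur twice in the whole list. Let $G$ be the quotient of $G'$ by these relators. Killing any $x\in\Omega$ kills $a$ and $S$, hence all of $G$.

For large $J$ the relators satisfy $C'(1/6)$ over the free product. So the factors embed in $G$, and $G$ is hyperbolic relative to them \cite{Pan}. As the factors are hyperbolic, so is $G$ \cite[Corollary~2.41]{Os06}. It is non-elementary because it contains $\Gamma_e$.

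To compute $e(G)$ we use the Bass--Serre tree of $G'$. Two edges meeting at a vertex of type $\gp a$ differ by a power $a^k$, and $|k|$ is a $G'$-invariant of this pair of edges. The pair has trivial stabilizer. Let $w,w'$ be relators and $\gamma\in G'$. If the axis of $w'$ shares three edges with the $\gamma$-translate of the axis of $w$, they share such a pair. Our choice of exponents then forces $w=w'$ and $\gamma\in\gp w$. So distinct axes share at most two edges, and the axis of $w$ has stabilizer $\gp w$.

Give the edges length $\Delta_0/4$, and view the tree as $\delta$-hyperbolic with $\delta=\min\{\delta_0,\Delta_0/1000\}$. For large $J$, Theorem~\ref{sc} applies to the conjugates of the groups $\gp w$. All pairs have order $1$, so there is no strict rotation. By (S2) and (S3), the finite subgroups of $G$ are the isomorphic images of those of $G'$, with the same induced automorphisms. Hence $e(G)=e(G')=e$.
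\end{proof}

\begin{rema}
Proposition~\ref{example} needs $m\geq4$, and Lemma~\ref{twist} needs $n$ to be divisible by $8$. For $e\equiv2\pmod4$, we do not know whether $e$ or $2e$ is a modulus for all non-elementary hyperbolic groups of local exponent $e$.
\end{rema}

\end{document}
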